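\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scriptE}{\mathcal{E}}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{Scaling-critical restriction to paraboloids of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scaling-critical Fourier restriction estimates beyond the Stein--Tomas exponent for the graph of every nondegenerate quadratic form, in all dimensions and all signatures. The main step is an inverse theorem, with polynomial bounds, for the Strichartz inequality for the non-elliptic Schr\"odinger equation. It also yields a refined Strichartz inequality, the existence of maximizers, and scaling-critical estimates for cones of arbitrary signature.
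\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, let $\phi$ be a real polynomial on $\R^d$, and let $\Lambda_\phi=|\det D^2\phi|^{1/(d+2)}$ be the density of affine surface measure on its graph. Call a pair $(p,q)$ admissible if
\begin{equation}\label{E:admissible}
\tfrac{2(d+1)}d<q\le\infty,\qquad q=\tfrac{(d+2)p'}d.
\end{equation}
In adjoint form, the affine restriction conjecture asserts that for admissible pairs,
\begin{equation}\label{E:affine}
\Bigl\|\int e^{i(t\phi(\xi)+x\cdot\xi)}f(\xi)\Lambda_\phi(\xi)\,d\xi\Bigr\|_{L^q_{t,x}(\R^{1+d})}\le C\|f\|_{L^p(\Lambda_\phi d\xi)},
\end{equation}
with $C$ depending only on $d$, $q$ and the degree of $\phi$. Affine invariance forces the equality in \eqref{E:admissible}, so estimates off this scaling line do not suffice.

Stovall \cite{St1} deduced \eqref{E:affine} from the elliptic restriction conjecture when $\phi$ is a polynomial in $|\xi|^2$ with non-negative coefficients. The sign condition excludes principal curvatures of opposite signs. For such hypersurfaces, as she observed, no estimate on the scaling line was available beyond the Stein--Tomas exponent
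$$
q_0:=\tfrac{2(d+2)}d .
$$
This has since been remedied for $d=2$ \cite{St2,CS}. For $d\ge3$ the problem has, to our knowledge, remained open even for the model case of an indefinite quadratic form. We pass $q_0$ in this case, for all dimensions and signatures. Set
$$
c_d:=\frac1{4(d+3)^4}.
$$

\begin{theorem}\label{T:main}
Let $(p,q)$ be admissible with $q>q_0-c_d$. Then \eqref{E:affine} holds for every real polynomial $\phi$ of degree two, with $C$ depending only on $d$ and $q$.
\end{theorem}

If $D^2\phi$ is singular, there is nothing to prove. Otherwise an affine change of variables, which leaves \eqref{E:affine} invariant, reduces matters to
$$
\phi(\xi)=Q(\xi):=B(\xi,\xi),\qquad B(a,b):=Ja\cdot b,
$$
where $J$ is diagonal with entries $\pm1$. We fix such a $Q$ and write
$$
\scriptE f(t,x)=\int e^{i(tQ(\xi)+x\cdot\xi)}f(\xi)\,d\xi .
$$
Let $U_t=e^{itQ(D)}$ be the corresponding unitary group on $L^2(\R^d)$, and let $Uv(t,x)=U_tv(x)$. Thus $\scriptE f=Uv$ when $\hat v=(2\pi)^df$. The case $q=q_0$ of the theorem is Strichartz's inequality \cite{Str},
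\begin{equation}\label{E:Strichartz}
\|Uv\|_{L^{q_0}(\R^{1+d})}\lesssim\|v\|_2 .
\end{equation}

Our second theorem shows that every $v$ for which the two sides of \eqref{E:Strichartz} are comparable correlates with a Gaussian, up to symmetry. Let $O(Q)=\{M:M^TJM=J\}$, a noncompact group when $Q$ is indefinite. For $M\in O(Q)$, $x,\xi\in\R^d$ and $r>0$, put
$$
\gamma(y)=e^{-|y|^2},\qquad\gamma_{M,x,\xi}(y)=e^{i\xi\cdot y}\gamma(M^{-1}(y-x)),\qquad D_rv(y)=r^{d/2}v(ry).
$$
Define
$$
\beta(v):=\sup_{s,M,x,\xi}|\langle U_sv,\gamma_{M,x,\xi}\rangle|,\qquad\beta^*(v):=\sup_{r>0}\beta(D_rv).
$$

\begin{theorem}\label{T:refined}
There is $\theta>0$, depending only on $d$, such that
$$
\|Uv\|_{L^{q_0}(\R^{1+d})}\lesssim\beta^*(v)^\theta\|v\|_2^{1-\theta},\qquad v\in L^2(\R^d).
$$
\end{theorem}

In the last section we deduce that the best constant in \eqref{E:Strichartz} is attained, and we transfer Theorem~\ref{T:main} to cones.

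The results are unconditional, but they fall short of the conjecture in two ways. The gain $c_d$ is small (we have not optimized it), and we treat only polynomials of degree two.

\subsection*{Sketch of proof}
For elliptic surfaces, one reaches the scaling line by combining a bilinear estimate with a Whitney decomposition \cite{TVV}. When $Q$ is indefinite, the bilinear estimates degenerate on pairs of frequencies whose difference is null, so the decomposition has to use the images of cubes under $O(Q)$. For $d=2$ there are two null directions, and the rectangles of a given shape tile the plane. For $d\ge3$ there is a continuum of null directions, and the boxes of a given size and eccentricity overlap heavily. We therefore use no frequency decomposition and no bilinear restriction theorem.

Instead we study the set $E=\{|Uv|\ge1\}$ for $\|v\|_2=1$. Its measure is $O(1)$ by \eqref{E:Strichartz}, and we need to gain a power of $\|\hat v\|_\infty$. If $E$ is large, a $TT^*$ argument shows that a bounded function on one time slice $E_s$ has an evolution with large $L^4$ norm. The kernel of $U_t$ is a quadratic phase, so this norm is an integral over parallelograms in $E_s$. Averaging in time discards all parallelograms except those whose sides $a,b$ satisfy $|B(a,b)|\le1$. A combinatorial argument then places a substantial part of $E_s$ in an $O(Q)$-image of a unit ball. Finally, a second $TT^*$ argument shows that, when $\beta(v)$ is small, $U_sv$ can concentrate on such a set only for a small set of times $s$.

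\subsection*{Prior results}
For definite $Q$, much more than Theorem~\ref{T:main} is known. The bilinear range follows from \cite{TVV,Tao}, and the diagonal restriction conjecture follows from the local smoothing theorem announced in \cite{OAI} (see \cite{Wang}). Refined Strichartz inequalities in this case go back to \cite{MVV,BV}.

For indefinite $Q$, bilinear estimates are due to Lee \cite{Lee} and Vargas \cite{Var}. When $d=2$, Stovall \cite{St2} obtained the scaling line for $q>\frac{10}3$, and Craig--Stovall \cite{CS} have recently studied the scaling line for hyperbolic surfaces in $\R^3$. Also for $d=2$, Rogers--Vargas \cite{RV} proved a refined Strichartz inequality, and Dodson--Marzuola--Pausader--Spirn \cite{DMPS} obtained a profile decomposition and the existence of maximizers. In higher dimensions, the estimates of Barron \cite{Bar} and Hickman--Iliopoulou \cite{HI} go beyond $q_0$ for many signatures, but lie off the scaling line.

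Several of our ingredients are familiar. The exchange of physical and frequency variables through the kernel of $U_t$ is the pseudoconformal symmetry, used in restriction theory by Carbery \cite{Car}. Counting parallelograms is the standard approach to near-equality in the Hausdorff--Young inequality (compare \cite{ChHY}). The selection of a parallelepiped in Section~\ref{S:combinat} is a form of dependent random choice, close in spirit to Christ's analysis of quasiextremals for the Radon transform \cite{ChQ}.

\subsection*{Notation}
We write $A\lesssim A'$ if $A\le CA'$, where $C$ depends only on $d$ and the Lebesgue exponents involved. All sets are Borel, and $B_1$ is the closed Euclidean unit ball. A \emph{$Q$-ball} is a set $x+MB_1$ with $x\in\R^d$ and $M\in O(Q)$; note that $|\det M|=1$. For a function $G$ or a set $E$ in $\R^{1+d}$, we denote the slice at time $s$ by $G_s$ or $E_s$. Throughout, $\kappa:=2(d+2)^2$.

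\section{Level sets: Statement of result}

Both theorems rest on the following estimate at a single height.

\begin{proposition}\label{P:level}
If $\|v\|_2\le1$, then
$$
|\{(t,x):|U_tv(x)|\ge1\}|\lesssim\beta(v)^{c_d}.
$$
\end{proposition}

Since $|\det M|=1$, the $L^1$ norm of $\hat\gamma_{M,x,\xi}$ does not depend on $M$, $x$ or $\xi$. Hence, by Plancherel,
\begin{equation}\label{E:beta sup}
\beta(v)\lesssim\|\hat v\|_\infty .
\end{equation}

We can move to any other height by scaling. Given $\lambda>0$, let $r=\lambda^{-2/d}$. Then $\|D_rv\|_2=\|v\|_2$ and $U_tD_rv(x)=\lambda^{-1}U_{r^2t}v(rx)$. Applying the proposition to $D_rv$ gives
\begin{equation}\label{E:all levels}
\lambda^{q_0}|\{|Uv|\ge\lambda\}|\lesssim\beta(D_rv)^{c_d},\qquad\|v\|_2=1.
\end{equation}

\section{Proof of the linear results}

In this section we assume Proposition~\ref{P:level}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
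With $r=\lambda^{-2/d}$ we have $\|\hat{D_rv}\|_\infty=\lambda\|\hat v\|_\infty$. By \eqref{E:beta sup}, \eqref{E:all levels} and homogeneity,
$$
\lambda^{q_0-c_d}|\{|Uv|\ge\lambda\}|\lesssim\|v\|_2^{q_0-2c_d}\|\hat v\|_\infty^{c_d}.
$$
Let $q_1=q_0-c_d$ and define $p_1$ by $q_1/p_1=q_0/2-c_d$. Then $q_1/p_1'=(d+2)/d$, so $(p_1,q_1)$ is admissible. For $|f|\le\chi_F$, the last display reads
$$
\lambda^{q_1}|\{|\scriptE f|\ge\lambda\}|\lesssim|F|^{q_1/p_1}.
$$
Thus $\scriptE$ is of restricted weak type $(p_1,q_1)$. Real interpolation with the $L^1\to L^\infty$ bound gives
\begin{equation}\label{E:Lorentz}
\|\scriptE f\|_{L^{q,p}}\lesssim\|f\|_p
\end{equation}
for all admissible pairs with $q_1<q<\infty$. Admissible pairs satisfy $p<q$, so $L^{q,p}\subseteq L^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:refined}]
Let $\|v\|_2=1$. By \eqref{E:all levels}, $\|Uv\|_{L^{q_0,\infty}}\lesssim\beta^*(v)^{c_d/q_0}$. By \eqref{E:Lorentz}, $\|Uv\|_{L^{q_0,2}}\lesssim1$. Therefore
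$$
\|Uv\|_{q_0}^{q_0}\lesssim\|Uv\|_{L^{q_0,\infty}}^{q_0-2}\|Uv\|_{L^{q_0,2}}^2\lesssim\beta^*(v)^{c_d(q_0-2)/q_0},
$$
which is the claim with $\theta=c_d(q_0-2)/q_0^2$.
\end{proof}

The proof of Proposition~\ref{P:level} occupies the next four sections.

\section{Preliminary reductions}

Fix $v$ with $0<\|v\|_2\le1$, and write $u=Uv$ and $\beta=\beta(v)$. We use two facts about the evolution.

The first is the formula for its kernel. For $h\in L^1\cap L^2$ and $t\ne0$,
\begin{equation}\label{E:kernel}
|U_th(z)|=(4\pi|t|)^{-d/2}\Bigl|\int e^{-iQ(z-y)/4t}h(y)\,dy\Bigr| .
\end{equation}

The second is the following $TT^*$ inequality. If $G\in L^2(\R^{1+d})$ has bounded support in time and $\delta>0$, then
\begin{equation}\label{E:TT}
|\langle u,G\rangle|^2\le2\delta\|G\|_2^2+\iint_{|t-s|>\delta}|\langle U_{t-s}G_s,G_t\rangle|\,ds\,dt.
\end{equation}
Indeed, $|\langle u,G\rangle|\le\|\int U_{-s}G_s\,ds\|_2$. Expand the square of this norm, and for $|t-s|\le\delta$ use $|\langle U_{t-s}G_s,G_t\rangle|\le\frac12(\|G_s\|_2^2+\|G_t\|_2^2)$.

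Let $\psi_{M,x}(y)=\gamma(M^{-1}(y-x))^2$. Then $\psi_{M,x}\le1$ everywhere, and $\psi_{M,x}\ge e^{-2}$ on $x+MB_1$. For $0<\rho\le1$, define the set of \emph{concentrated times}
$$
I_\rho:=\Bigl\{s\in\R:\int\psi_{M,x}|u_s|^2>\rho\ \text{ for some }M\in O(Q),\ x\in\R^d\Bigr\}.
$$
This set is open. We call the remaining times \emph{diffuse}, and we estimate the two kinds of times separately.

\begin{lemma}\label{L:concentrated}
$\min\{|I_\rho|,1\}\lesssim\beta^{1/d}\rho^{-(d+2)/d}$.
\end{lemma}

\begin{lemma}\label{L:diffuse}
Let $E^\rho=\{(s,x):s\notin I_\rho,\ |u_s(x)|\ge1\}$. Then
$$
\min\{|E^\rho|,1\}\lesssim\rho^{1/(\kappa(d+3))}.
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:level}, assuming the lemmas]
By \eqref{E:Strichartz}, we may assume that $\beta$ is smaller than any prescribed constant depending on $d$. Take $\rho=\beta^{1/(2(d+2))}$. The right sides in both lemmas, including their implicit constants, are then less than $1$, so the minima may be dropped.

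By Chebyshev's inequality, every time slice of $\{|u|\ge1\}$ has measure at most $1$. Hence
$$
|\{|u|\ge1\}|\le|I_\rho|+|E^\rho|\lesssim\beta^{\frac1{2d}}+\beta^{\frac1{4(d+2)^3(d+3)}}\lesssim\beta^{c_d}.\qedhere
$$
\end{proof}

\section{The concentrated times}

\begin{proof}[Proof of Lemma~\ref{L:concentrated}]
Let $I\subseteq I_\rho$ be bounded, with measure $m\in(0,1]$. It suffices to bound $m$.

The integral in the definition of $I_\rho$ is continuous in $(M,x)$, so these parameters may be restricted to a countable dense set. We can therefore choose $(M_s,x_s)$ measurably, for $s\in I$, so that $\psi_s:=\psi_{M_s,x_s}$ satisfies $\int\psi_s|u_s|^2>\rho$. Define
$$
G_s=\chi_I(s)\psi_su_s,\qquad X=\langle u,G\rangle=\int_I\int\psi_s|u_s|^2\,dx\,ds.
$$
Then
$$
X\ge\rho m,\qquad\|G\|_2^2\le X,\qquad\|G_s\|_1\le\|\psi_s\|_2\lesssim1 .
$$

We claim that for $0<\delta\le1$,
\begin{equation}\label{E:pointwise}
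\|U_\tau G_s\|_\infty\lesssim\delta^{-d}\beta,\qquad|\tau|>\delta .
\end{equation}
In \eqref{E:kernel}, write $y=x_s+M_sw$. Since $M_s$ preserves $Q$,
$$
Q(z-y)=Q(z-x_s)-2B(z-x_s,M_sw)+Q(w).
$$
Now $\psi_s(y)=\gamma(w)^2$. We combine one factor of $\gamma(w)$ with the quadratic phase and take the Fourier transform of the resulting Gaussian:
$$
\gamma(w)e^{-iQ(w)/4\tau}=\int e^{i\zeta\cdot w}a_\tau(\zeta)\,d\zeta,\qquad\|a_\tau\|_1=\bigl(1+(4\tau)^{-2}\bigr)^{d/4}\lesssim\delta^{-d/2}.
$$
For fixed $\zeta$, the remaining phase is affine in $y$. The integral in $y$ thus has modulus $|\langle u_s,\gamma_{M_s,x_s,\xi}\rangle|$ for some $\xi$, and this is at most $\beta$. Together with the factor $(4\pi|\tau|)^{-d/2}$, this proves \eqref{E:pointwise}.

Apply \eqref{E:TT} with $\delta=\rho m/4\le X/4$. By \eqref{E:pointwise},
$$
X^2\le\tfrac12X^2+Cm^2\delta^{-d}\beta .
$$
Hence $\rho^2\lesssim(\rho m)^{-d}\beta$, which is the required bound on $m$.
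\end{proof}

\section{Reduction to a combinatorial estimate}

For $S\subseteq\R^d$ of finite measure, define
$$
\Pi(S):=\bigl|\{(x,a,b):x,\ x+a,\ x+b,\ x+a+b\in S,\ |B(a,b)|\le1\}\bigr| .
$$
This quantity controls the $L^4$ norm of the evolution away from time zero.

\begin{lemma}\label{L:L4}
If $|h|\le\chi_S$ and $0<\delta\le1$, then
$$
\int_{|t|>\delta}\|U_th\|_4^4\,dt\lesssim\delta^{1-d}\,\Pi(S).
$$
\end{lemma}

\begin{proof}
For $\sigma\in\R$, let
$$
N(\sigma)=\iiint h(x)\overline{h(x+a)}\,\overline{h(x+b)}h(x+a+b)e^{i\sigma B(a,b)}\,dx\,da\,db.
$$
The integral converges absolutely. We have
$$
Q(x)-Q(x+a)-Q(x+b)+Q(x+a+b)=2B(a,b),
$$
so Plancherel shows that $N(\sigma)$ is a positive constant times $\|\hat{he^{i\sigma Q/2}}\|_4^4$. In particular $N\ge0$.

By \eqref{E:kernel},
$$
|U_th(z)|=(4\pi|t|)^{-d/2}\,\bigl|\hat{he^{-iQ/4t}}(-Jz/2t)\bigr| .
$$
Thus $\|U_th\|_4^4=C|t|^{-d}N(-1/2t)$.

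Fix a non-negative Schwartz function $\varphi$ on $\R$ with $\varphi\ge1$ on $[-1,1]$ and $\hat\varphi$ supported in $[-1,1]$. Substituting $\sigma=-1/2t$, and using $d\ge2$ and $N\ge0$, we get
$$
\int_{|t|>\delta}\|U_th\|_4^4\,dt\lesssim\int_{|\sigma|\le1/\delta}|\sigma|^{d-2}N(\sigma)\,d\sigma\le\delta^{2-d}\int\varphi(\delta\sigma)N(\sigma)\,d\sigma .
$$
Integrating in $\sigma$ first replaces $e^{i\sigma B(a,b)}$ by $\delta^{-1}\hat\varphi(-B(a,b)/\delta)$. This is $O(\delta^{-1})$, and it vanishes unless $|B(a,b)|\le\delta\le1$.
\end{proof}

The following is our combinatorial estimate.

\begin{lemma}\label{L:combinat}
Let $|S|\le1$, and suppose that $S$ meets every $Q$-ball in a set of measure at most $\rho$. Then $\Pi(S)\lesssim\rho^{1/\kappa}|S|$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:diffuse}, assuming Lemma~\ref{L:combinat}]
Let $E\subseteq E^\rho$ be bounded, with measure $\eta\in(0,1]$. It suffices to bound $\eta$.

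Each slice $E_s$ has measure at most $1$. Since $s\notin I_\rho$ whenever $E_s\neq\emptyset$, each slice meets every $Q$-ball in measure at most $e^2\rho$. Lemma~\ref{L:combinat} therefore gives
\begin{equation}\label{E:Pi slices}
\int\Pi(E_s)\,ds\lesssim\rho^{1/\kappa}\eta .
\end{equation}

Let $G=\chi_Eu/|u|$, so that $\langle u,G\rangle\ge\eta$ and $\|G\|_2^2=\eta$. We apply \eqref{E:TT} with $\delta=\eta/8$. The first term on its right side equals $\eta^2/4$. By \eqref{E:kernel}, the pairs with $|t-s|>L$ contribute at most $CL^{-d/2}\eta^2$. This is at most $\eta^2/4$ for a suitable $L\ge1$ depending only on $d$.

The remaining pairs are handled by H\"older's inequality, Lemma~\ref{L:L4} and \eqref{E:Pi slices}:
\begin{align*}
\tfrac12\eta^2&\le\iint_{\delta<|t-s|\le L}\|U_{t-s}G_s\|_4\,|E_t|^{3/4}\,ds\,dt\\
&\le\Bigl(\int\int_{|\tau|>\delta}\|U_\tau G_s\|_4^4\,d\tau\,ds\Bigr)^{1/4}(2L\eta)^{3/4}
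\lesssim\bigl(\eta^{1-d}\rho^{1/\kappa}\bigr)^{1/4}\eta .
\end{align*}
Rearranging, $\eta^{d+3}\lesssim\rho^{1/\kappa}$.
\end{proof}

\section{Proof of the combinatorial estimate}\label{S:combinat}

We begin with a known bound for determinants (see \cite{Gre} for more general statements), and include a short proof.

\begin{lemma}\label{L:det}
There is $c>0$, depending only on $d$, such that whenever $F\subseteq\R^d$ and $0<|F|<\infty$,
$$
\bigl|\{(b_1,\dots,b_d)\in F^d:|\det(b_1,\dots,b_d)|\ge c|F|\}\bigr|\ge\tfrac12|F|^d.
$$
\end{lemma}

\begin{proof}
Consider the measure of the complementary subset of $F^d$. If the components of the $b_j$ orthogonal to a given direction are held fixed, the determinant is a linear function of their components along that direction. By the Brascamp--Lieb--Luttinger rearrangement inequality \cite{BLL}, the measure in question does not decrease under Steiner symmetrization of $F$.

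A suitable sequence of symmetrizations converges in $L^1$ to a centered ball, so we may assume that $F$ is such a ball. By scaling, we may assume that $|F|=1$. The claim then holds for small $c$, because the determinant vanishes only on a null set.
\end{proof}

\begin{lemma}\label{L:select}
Let $D\subseteq\R^d$ with $|D|\le1$, and let $H\subseteq D\times D$ with $|H|\ge\eps>0$. There exist $b_1,\dots,b_d\in D$ with $|\det(b_1,\dots,b_d)|\gtrsim\eps$ such that the set
$$
H':=\{(a,b)\in H:(a,b_j)\in H\text{ for }j=1,\dots,d\}
$$
has measure $|H'|\gtrsim\eps^{d+1}$.
\end{lemma}

\begin{proof}
Let $H_a=\{b:(a,b)\in H\}$, and let $\Omega$ be the set of tuples in $D^d$ whose determinant has modulus at least $c\eps/2$. By Fubini and Lemma~\ref{L:det},
\begin{align*}
\int_\Omega|H'|\,db_1\cdots db_d&=\int_D|H_a|\,|\Omega\cap(H_a)^d|\,da\\
&\ge\frac12\int_{\{|H_a|\ge\eps/2\}}|H_a|^{d+1}\,da\ge\frac12\Bigl(\frac\eps2\Bigr)^{d+1}.
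\end{align*}
In the last step we used that the points $a$ with $|H_a|<\eps/2$ account for at most $\eps/2$ of $|H|$. Since $|\Omega|\le1$, some tuple in $\Omega$ has the required property.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:combinat}]
We may assume that $\Pi(S)>0$. Write $\Pi(S)=\eps|S|$; then $\eps\le|S|^2\le1$. We must find a $Q$-ball that meets $S$ in measure $\gtrsim\eps^\kappa$.

By Fubini, there is $x\in S$ such that, with $D=S-x$, the set
$$
H=\{(a,b)\in D\times D:a+b\in D,\ |B(a,b)|\le1\}
$$
has measure at least $\eps$.

\smallskip
\emph{Step 1: Confining the first side.}
Lemma~\ref{L:select} gives vectors $b_1,\dots,b_d$ and a set $H_1\subseteq H$ with $|H_1|\gtrsim\eps^{d+1}$. By the definition of $H$, we have $H_1\subseteq P_1\times D$, where
$$
P_1:=\{a:|B(a,b_j)|\le1,\ j=1,\dots,d\}.
$$
Consequently
\begin{equation}\label{E:P1}
|P_1|=\frac{2^d}{|\det(b_1,\dots,b_d)|}\lesssim\eps^{-1},\qquad|D\cap P_1|\ge|H_1|\gtrsim\eps^{d+1}.
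\end{equation}

\smallskip
\emph{Step 2: Confining the second side.}
Apply Lemma~\ref{L:select} to $H_1$, with the two variables interchanged. We obtain $a_1,\dots,a_d$ with $|\det(a_1,\dots,a_d)|\gtrsim\eps^{d+1}$, for which
$$
H_2:=\{(a,b)\in H_1:(a_j,b)\in H_1\text{ for all }j\}
$$
has measure $\gtrsim\eps^{(d+1)^2}$. Since $H_2$ is nonempty, each $a_j$ lies in $P_1$. Moreover $H_2\subseteq P_1\times P_2$, where
$$
P_2:=\{b:|B(a_j,b)|\le1,\ j=1,\dots,d\}.
$$

The set $P_1$ is convex and symmetric, so any $d$ of its points have determinant $O(|P_1|)$. By Cramer's rule and \eqref{E:P1}, each $a\in P_1$ is a linear combination of the $a_j$ with coefficients $O(\eps^{-(d+2)})$. It follows that
\begin{equation}\label{E:flat}
|B(a,b)|\lesssim\eps^{-(d+2)},\qquad a\in P_1,\ b\in P_2.
\end{equation}

\smallskip
\emph{Step 3: Comparing the two parallelepipeds.}
Let $P=P_1\cap P_2$. Here we use the fourth vertex of the parallelograms. For each $z$, the difference of any two points of $P_1\cap(z-P_2)$ lies in $2P$, so that set has measure at most $2^d|P|$. Since $a+b\in D$ for all $(a,b)\in H_2$,
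$$
\eps^{(d+1)^2}\lesssim|H_2|\le\int_D|P_1\cap(z-P_2)|\,dz\le2^d|P|.
$$

Take a maximal family of disjoint translates of $\frac12P$ with centers in $P_1$. These translates lie in $2P_1$, and the translates of $P$ with the same centers cover $P_1$. Thus $P_1$ is covered by
\begin{equation}\label{E:cover}
O(|P_1|/|P|)=O\bigl(\eps^{-1-(d+1)^2}\bigr)
\end{equation}
translates of $P$.

\smallskip
\emph{Step 4: Passing to $Q$-balls.}
By John's theorem, there is an invertible matrix $T$ with $TB_1\subseteq P\subseteq\sqrt d\,TB_1$. By \eqref{E:flat}, the symmetric matrix $T^TJT$ has norm $O(\eps^{-(d+2)})$. It has the same signature as $J$, so the spectral theorem gives an invertible $R$ with
$$
T^TJT=R^TJR,\qquad\|R\|\lesssim\eps^{-(d+2)/2}.
$$
Then $M:=TR^{-1}$ belongs to $O(Q)$, and $P\subseteq\sqrt d\,\|R\|\,MB_1$. Hence $P$ is covered by $O(\eps^{-d(d+2)/2})$ translates of $MB_1$.

Combining this with \eqref{E:P1} and \eqref{E:cover}, we find a $Q$-ball that meets $D$ in measure $\gtrsim\eps^k$, where
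$$
k=(d+1)+1+(d+1)^2+\tfrac12d(d+2)\le\kappa .
$$
Translating by $x$ completes the proof.
\end{proof}

This finishes the proof of Proposition~\ref{P:level}, and hence of Theorems~\ref{T:main} and~\ref{T:refined}.

\section{Extensions and remarks}

Theorem~\ref{T:refined} supplies the missing ingredient in the standard compactness argument for maximizers (compare \cite{FVV,DMPS}).

\begin{corollary}\label{C:max}
For every $d\ge2$ and every signature, the supremum
$$
A:=\sup_{\|v\|_2=1}\|Uv\|_{q_0}
$$
is attained. Every maximizing sequence has a subsequence that converges in $L^2$ after its terms are transformed by symmetries.
\end{corollary}

Here the symmetries are generated by translations, modulations, the operators $D_r$ and $U_s$, and the maps $v\mapsto v\circ M$ with $M\in O(Q)$. Each of them preserves both $\|v\|_2$ and $\|Uv\|_{q_0}$.

\begin{proof}
Let $(v_n)$ be a maximizing sequence of unit vectors. Theorem~\ref{T:refined} gives $\beta^*(v_n)\gtrsim A^{1/\theta}$ for large $n$. After applying symmetries, we may assume that $|\langle v_n,\gamma\rangle|$ is bounded below. Passing to a subsequence, $v_n\rightharpoonup v\ne0$. Let $w_n=v_n-v$.

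We claim that $Uw_n\to0$ in $L^2_{\rm loc}(\R^{1+d})$. Given $\ell>0$, split $w_n$ into one piece with frequencies in $[-\ell,\ell]^d$ and $d$ further pieces, the $j$th having frequencies in $\{|\xi_j|>\ell\}$. The evolution of the first piece tends to zero pointwise and boundedly, by weak convergence. If $w$ is the $j$th piece, change variables from $\xi_j$ to $Q(\xi)$ on each of the regions $\pm\xi_j>\ell$. Plancherel then gives
$$
\sup_{x_j}\int|Uw|^2\,dt\prod_{i\ne j}dx_i\lesssim\ell^{-1}\|w\|_2^2 .
$$
Letting $n\to\infty$ and then $\ell\to\infty$ proves the claim.

Along a further subsequence, $Uv_n\to Uv$ almost everywhere. The Br\'ezis--Lieb lemma \cite{BL} now yields
$$
A^{q_0}=\|Uv\|_{q_0}^{q_0}+\lim_n\|Uw_n\|_{q_0}^{q_0}\le A^{q_0}\Bigl(\|v\|_2^{q_0}+(1-\|v\|_2^2)^{q_0/2}\Bigr).
$$
Since $q_0>2$ and $v\ne0$, this forces $\|v\|_2=1$. Hence $v_n\to v$ in $L^2$, and $v$ is a maximizer.
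\end{proof}

Next, the slicing method of Drury--Guo \cite{DG} and Nicola \cite{Nic} carries Theorem~\ref{T:main} over to cones. Up to a linear map and a null set, every nondegenerate indefinite quadratic cone in $\R^{d+2}$ has the form $\{\tau\eta=Q(\xi),\ \eta\ne0\}$. Its invariant measure is $d\mu=d\xi\,d\eta/|\eta|$.

\begin{corollary}\label{C:cone}
If $(p,q)$ is admissible and $q_0-c_d<q<\infty$, then
$$
\Bigl\|\int e^{i(tQ(\xi)/\eta+x\cdot\xi+y\eta)}f(\xi,\eta)\,d\mu\Bigr\|_{L^q_{t,x,y}(\R^{d+2})}\lesssim\|f\|_{L^p(\mu)}.
$$
\end{corollary}

\begin{proof}
For $2\le q<\infty$ and $q'\le p\le q$, we have
\begin{equation}\label{E:Pitt}
\Bigl\|\int e^{iy\eta}F(\eta,t,x)\,d\eta\Bigr\|_{L^q_{t,x,y}}\lesssim\bigl\||\eta|^{\frac1{q'}-\frac1p}F\bigr\|_{L^p_\eta L^q_{t,x}}.
\end{equation}
For $p=q'$, this follows from the Hausdorff--Young and Minkowski inequalities. For $p=q$, it follows from Fubini and Paley's inequality $\|\hat g\|_q^q\lesssim\int_\R|g|^q|\eta|^{q-2}\,d\eta$. The intermediate cases follow by interpolation with change of weight. Admissible pairs satisfy $q'<p<q$.

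Take $F(\eta,t,x)=|\eta|^{-1}\scriptE[f(\cdot,\eta)](t/\eta,x)$. By Theorem~\ref{T:main},
$$
\|F(\eta)\|_{L^q_{t,x}}\lesssim|\eta|^{-1/q'}\|f(\cdot,\eta)\|_p .
$$
Inserting this in \eqref{E:Pitt} proves the corollary.
\end{proof}

We end by recording what is left open. The proof of Lemma~\ref{L:L4} relies on the phase of the kernel being exactly quadratic, so that $\|U_th\|_4^4$ is an integral over exact parallelograms. We do not have a substitute for this when $\phi$ has higher degree. In particular, the present argument does not remove the sign condition from the theorem of \cite{St1}. For indefinite quadratic $\phi$ and $d\ge3$, the admissible range $\frac{2(d+1)}d<q\le q_0-c_d$ is also not reached.

\end{document}
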